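\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,tikz,hyperref}

\def\Fix{\operatorname{Fix}}
\def\Tr{\operatorname{Tr}}
\def\cas{\operatorname{cas}}
\def\diag{\operatorname{diag}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\EE{\mathcal{E}}
\def\HH{\mathcal{H}}
\def\II{\mathcal{I}}
\def\OO{\mathcal{O}}
\def\RR{\mathcal{R}}
\def\SSS{\mathcal{S}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Tubes with crossing walls]{Tubes with crossing walls and the quantum groups between $U_N$ and $U_N^+$}
\author{Claude}
\date{Autonomous unpublished manuscript}

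\begin{abstract}
We use nested tubes whose walls may cross to prove that, for every $N\geq 2$, every compact quantum group between the unitary group $U_N$ and the free unitary quantum group $U_N^+$ is easy. This yields a complete list of the compact quantum groups between $SU_N$ and $U_N^+$.
\end{abstract}

\maketitle

\section{Introduction}

Schur--Weyl duality describes the invariants of the unitary group $U_N$ by diagrams. A vector in a tensor product of copies of $\C^N$ and its conjugate is fixed precisely when it is a linear combination of pairings of the tensor legs. Woronowicz's Tannaka--Krein duality \cite{Wor88} runs in the other direction, and recovers a compact quantum group from its fixed vectors. Banica \cite{Ban97} showed that the non-crossing pairings correspond in this way to Wang's free unitary quantum group $U_N^+$ \cite{Wang95}.

A basic problem in the theory is to find all the quantum versions of $U_N$, that is, all compact quantum groups $G$ with $U_N\subseteq G\subseteq U_N^+$. Such a quantum group is called \emph{easy} if its fixed vectors are spanned by individual pairings \cite{BS09,TW17}. Intermediate examples were found by Bhowmick, D'Andrea and D\k{a}browski \cite{BDD11}, Bichon and Dubois-Violette \cite{BDV13}, and Banica and Bichon \cite{BB17a,BB17b}. Mang and Weber \cite{MW20,MW21} then classified the easy ones. They form two infinite families, one indexed by the positive integers and the other by the additive subsemigroups of $\N_0=\{0,1,2,\dots\}$.

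To our knowledge it has remained open whether this list contains every intermediate quantum group. A linear combination of pairings can be fixed when none of its terms is, and for a given $N$ the pairings of many legs are not even linearly independent. Non-easy quantum groups do exist in the analogous interval between $S_N$ and $O_N^+$ \cite{GW20}. The closest result we know that does not assume easiness is due to Banica, Bichon, Collins and Curran \cite{BBCC13}, who proved that nothing lies strictly between $O_N$ and its half-liberation $O_N^*$. Their proof passes to projective versions, which in that case are classical groups.

In \cite{BR25} Brownlowe and Robertson described the representations of the quantum automorphism group of a homogeneous rooted tree by \emph{tubular partitions}. These are non-crossing diagrams nested inside one another, and they are organised by an endofunctor that encloses a diagram in a further tube. Their planar sections are the coloured diagrams of Bisch and Jones \cite{BJ97}. The same structure is present in $U_N^+$. If $u$ is the fundamental representation, then $u\otimes\alpha\otimes\bar u$ is $\alpha$ inside a tube, and each string of a non-crossing pairing is a wall lying at a definite depth. In the semigroup family of Mang and Weber, walls at certain depths are allowed to cross.

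In this paper we use tubes to solve the problem. We prove that for every $N\geq2$ each quantum group between $U_N$ and $U_N^+$ is easy, so that the list of Mang and Weber is complete. We also show that only one further family appears when $U_N$ is replaced by $SU_N$. Crossing walls create regions that cannot be reached by words in $u$ and $\bar u$. Enclosing a vector in a tube lets us say what it means for it to be fixed by $G$ in any such region, and we can then study a shortest fixed vector that the pairings do not explain. Shortest relations of this kind were used by Izumi, Morrison and Penneys \cite{IMP16} and Liu \cite{Liu15} for composites of small fusion categories. In our setting the Casimir operator of $SU_N$ either rules the vector out or produces a new pairing from it.

Section~\ref{sec:prelims} collects what we need about fixed vectors, pairings and the Casimir operator. Section~\ref{sec:tubes} develops the category of tubes with crossing walls. The classification is stated and proved in Section~\ref{sec:main}.

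\section{Preliminaries}\label{sec:prelims}

Throughout the paper $N\geq 2$ and $V=\C^N$. Representations are finite-dimensional and unitary. We refer to \cite{NT13} for the general theory.

\subsection{Compact quantum groups and their fixed vectors}

We identify a compact quantum group $G$ with the Hopf $*$-algebra $\OO(G)$ of coefficients of its representations. We write $\HH_\alpha$ for the space of a representation $\alpha$, and $\alpha\beta$ for a tensor product.

All our quantum groups are of Kac type. So the conjugate $\bar\alpha$ is unitary on $\overline{\HH}_\alpha$, and the \emph{cup} $\sum_i e_i\otimes\bar e_i$, where $(e_i)$ is an orthonormal basis, is a fixed vector of $\alpha\bar\alpha$. Its adjoint is called \emph{contraction}. Intertwiners $\alpha\to\beta$ correspond to fixed vectors of $\beta\bar\alpha$. Fixed vectors are closed under tensor products, contraction of neighbouring legs, \emph{rotation} $\HH_\alpha\otimes\HH_\beta\to\HH_\beta\otimes\HH_\alpha$, and \emph{reflection} $\xi\mapsto\bar\xi$, where we identify $\overline{\alpha\beta}$ with $\bar\beta\bar\alpha$.

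\begin{definition}
Let $\xi$ be a unit vector in a tensor product. The \emph{density} of $\xi$ on a set of legs is the partial trace, over the other legs, of the projection onto $\C\xi$.
\end{definition}

For $\xi\in\HH_\alpha\otimes\HH_\beta$, the density on $\HH_\alpha$ is the vector of $\alpha\bar\alpha$ obtained by contracting $\beta\bar\beta$ in $\xi\otimes\bar\xi$. Hence the density of a fixed vector on cyclically consecutive legs is an intertwiner.

The $*$-algebra $\OO(U_N^+)$ is universal for the entries of an $N\times N$ matrix $u$ such that $u^+:=u$ and $u^-:=\bar u=(u_{ij}^*)$ are unitary. We write $G\subseteq G'$ if there is a surjective Hopf $*$-homomorphism $\OO(G')\to\OO(G)$ preserving $u$. A \emph{sign word} is a sequence $\epsilon\in\{+,-\}^m$, and it is \emph{balanced} if the two signs occur equally often. We write $\Fix_G(\epsilon)$ for the space of $G$-fixed vectors of $u^\epsilon:=u^{\epsilon_1}\cdots u^{\epsilon_m}$.

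We use Tannaka--Krein duality \cite{Wor88,Wang97} in two forms. First, $G\subseteq G'$ if and only if $\Fix_{G'}(\epsilon)\subseteq\Fix_G(\epsilon)$ for all $\epsilon$. Second, suppose that a quantum group is defined by requiring certain maps between words in its generating representations to be intertwiners. Then all intertwiners between such words are generated by these maps, identities and cups, using linear combinations, tensor products, composition and adjoints.

\subsection{Pairings and easy quantum groups}

A \emph{pairing} $p$ of a sign word divides its points into \emph{strings}, each joining a $+$ to a $-$. Let $\xi_p$ be the sum of the standard basis tensors whose indices agree along every string. The vectors $\xi_p$ span the fixed vectors of $U_N$, and those with $p$ non-crossing span the fixed vectors of $U_N^+$ \cite{Ban97}.

A \emph{category of pairings} is a set $\EE$ of pairings that contains the pairing of $(+,-)$ and is closed under juxtaposition, contraction, rotation and reflection. This is the one-line form of the definition in \cite{TW17}. The \emph{easy quantum group} $G_\EE$ is the quantum group whose fixed vectors are spanned by $\{\xi_p:p\in\EE\}$. For any $G\subseteq U_N^+$ the set
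\[
\EE(G):=\{p:\xi_p\text{ is fixed by }G\}
\]
is a category of pairings, and $G\subseteq G_{\EE(G)}$.

\begin{definition}
Given a sign word $\epsilon$, read the signs as $\pm1$ and put $h_0=0$ and $h_i=\epsilon_1+\dots+\epsilon_i$. The \emph{level} of the point $i$ is $\min(h_{i-1},h_i)$.
\begin{enumerate}
\item For $r\geq1$, let $\SSS_r$ be the set of pairings in which every string joins points whose levels are congruent modulo $r$.
\item For a subsemigroup $D$ of $(\N_0,+)$, possibly empty, let $\II_D$ be the set of pairings in which every string joins points of equal level, and strings of levels $\ell,\ell'$ cross only if $|\ell-\ell'|\notin D$.
\end{enumerate}
\end{definition}

\begin{example}
The pairing below is drawn with its signs and levels. It shows two tubes passing through each other, and it belongs to $\II_D$ exactly when $1\notin D$.
\begin{center}
\begin{tikzpicture}[x=0.9cm,y=0.35cm]
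\foreach \i/\s/\l in {1/+/0,2/-/0,3/-/-1,4/+/-1,5/+/0,6/-/0,7/-/-1,8/+/-1}{
\fill (\i,0) circle (1.5pt);
\node at (\i,-1) {$\s$};
\node at (\i,-2.3) {$\scriptstyle\l$};}
\draw (1,0)--(1,2)--(6,2)--(6,0);
\draw (2,0)--(2,1)--(5,1)--(5,0);
\draw[dashed] (3,0)--(3,4)--(8,4)--(8,0);
\draw[dashed] (4,0)--(4,3)--(7,3)--(7,0);
\end{tikzpicture}
\end{center}
\end{example}

The following result was proved by Mang and Weber. They state it using the sum of the signs between two points of opposite sign, which is the difference of the levels of those points.

\begin{thm}[\cite{MW20,MW21}]\label{thm:MW}
The sets $\SSS_r$ and $\II_D$ are pairwise distinct categories of pairings, and there are no others.
\end{thm}

In particular $G_{\SSS_1}=U_N$ and $G_{\II_{\N_0}}=U_N^+$.

\subsection{The Casimir operator}

Fix a basis $(Z_s)$ of the traceless self-adjoint $N\times N$ matrices with $\Tr(Z_sZ_{s'})=\delta_{s,s'}N/(N^2-1)$. These act as traceless self-adjoint operators in every representation of $U_N$. The Casimir operator $C=\sum_sZ_s^2$ acts on the irreducible representation of highest weight $\mu=(\mu_1\geq\dots\geq\mu_N)$ as the scalar
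\begin{equation}\label{eq:cas}
\frac{N}{N^2-1}\Big(\sum_i\mu_i^2+\sum_{i<j}(\mu_i-\mu_j)-\frac{|\mu|^2}{N}\Big),\qquad |\mu|:=\sum_i\mu_i.
\end{equation}
In particular $C=1$ on $V$ and on $\overline V$. For a representation $\alpha$ of $U_N$, let $\cas(\alpha)$ be the normalised trace of $C$ on $\HH_\alpha$. Then $\cas(\alpha\beta)=\cas(\alpha)+\cas(\beta)$, and $\cas(\alpha)>0$ unless $SU_N$ acts trivially.

\begin{notation}\label{note:z}
Let $\xi$ be a $U_N$-fixed unit vector in a tensor product. For a set $A$ of legs, let $Z_s^A$ be the action of $Z_s$ on those legs, and put
\[
z_A:=(Z_s^A\xi)_s.
\]
Then $z_A=\sum_{i\in A}z_i$, the inner products $\langle z_i,z_j\rangle$ are real, and the sum of all the $z_i$ is zero. If $\rho$ is the density of $\xi$ on $A$, then $\|z_A\|^2=\Tr(\rho C)$.
\end{notation}

For an alternating sign word of length $m$, let $f_m$ be the common kernel of the contractions of neighbouring legs. By \cite{Ban97} it is an irreducible representation of $U_N^+$, and for $m\geq1$ tensoring it with the next leg of the alternating word gives $f_{m+1}\oplus f_{m-1}$. We omit the first sign from the notation. By induction it does not affect the numbers
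\[
d_m:=\dim f_m,\qquad c_m:=\cas(f_m),\qquad \Delta_m:=c_m-c_{m-1}.
\]
Up to scale, the $c_m$ are the eigenvalues of a generator on $O_N^+$ that appears in \cite{CFK14}.

\begin{lemma}\label{lem:convex}
We have $1=\Delta_1<\Delta_2<\Delta_3<\cdots$ and $\Delta_2=(N^2+1)/(N^2-1)$.
\end{lemma}

\begin{proof}
The fusion rule gives $d_{m+1}+d_{m-1}=Nd_m$ and
\[
d_{m+1}c_{m+1}+d_{m-1}c_{m-1}=Nd_m(c_m+1).
\]
Hence
\[
\Delta_{m+1}=1+\frac{d_{m-1}}{d_{m+1}}(1+\Delta_m).
\]
Since $\Delta_1=1$, this gives the value of $\Delta_2$. The identity $d_m^2-d_{m-1}d_{m+1}=1$ shows that $d_{m-1}/d_m$ increases with $m$, and hence so does $d_{m-1}/d_{m+1}$. The inequalities follow by induction.
\end{proof}

\section{The category of tubes with crossing walls}\label{sec:tubes}

In this section we give each level its own copy of the fundamental representation. We then use tubes to extend the fixed vectors of an intermediate quantum group to the resulting larger category.

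\subsection{Walls}

\begin{definition}
Let $D$ be a subsemigroup of $\N_0$. Let $K_D$ be the compact quantum group generated by representations $v_\ell$ on $V$, for $\ell\in\Z$, subject to the following relations: $v_\ell$ and $\bar v_\ell$ are unitary, and the entries of $v_\ell$ commute with those of $v_{\ell'}$ and $\bar v_{\ell'}$ whenever $|\ell-\ell'|\notin D$. We call the indices $\ell$ \emph{walls}.
\end{definition}

So $K_D$ is a graph product \cite{CF17} of copies of a quantum group $H$, where $H=U_N^+$ if $0\in D$ and $H=U_N$ otherwise. Sending every $v_\ell$ to the fundamental representation embeds $U_N$ diagonally in $K_D$. This is how $U_N$ will act on representations of $K_D$.

A \emph{wall word} $\gamma$ is a finite sequence of pairs $(\ell_i,\epsilon_i)$ of a wall and a sign. We put $v^\gamma=v_{\ell_1}^{\epsilon_1}\cdots v_{\ell_m}^{\epsilon_m}$, and write $\bar\gamma$ for the reversed word with the signs changed. A pairing of $\gamma$ is \emph{admissible} if every string joins two points on the same wall, and strings on walls $\ell,\ell'$ cross only if $|\ell-\ell'|\notin D$.

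\begin{lemma}\label{lem:admissible}
The $K_D$-fixed vectors of $v^\gamma$ are spanned by the admissible pairings.
\end{lemma}

\begin{proof}
The commutation relations say that the flips $v_\ell^\pm v_{\ell'}^\pm\to v_{\ell'}^\pm v_\ell^\pm$ are intertwiners when $|\ell-\ell'|\notin D$. By Tannaka--Krein duality, the fixed vectors are spanned by diagrams built from these flips, cups and contractions. Two strings with interlaced endpoints must meet at a flip, so every such diagram is a multiple of an admissible pairing. Conversely, draw an admissible pairing by straight chords in general position in a disc. Only strings with interlaced endpoints meet, so this is a diagram of the required kind.
\end{proof}

Now let $(K,\EE)$ be either $(K_D,\II_D)$ or $(U_N^r,\SSS_r)$. In the second case $v_\ell$ denotes the fundamental representation of the factor with index $\ell$ modulo $r$. Form the Hopf $*$-algebra $\OO(K)\rtimes\Z$ by adjoining a group-like unitary $t$ with $tv_\ell t^{-1}=v_{\ell+1}$. It is graded by the powers of $t$.

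\begin{lemma}\label{lem:model}
The assignment $u\mapsto v_0t$ embeds $\OO(G_\EE)$ in $\OO(K)\rtimes\Z$. It sends $u^\epsilon$ to $v^\gamma t^h$, where $h$ is the sum of the signs and $\gamma$ labels each point of $\epsilon$ by its level.
\end{lemma}

\begin{proof}
The representations $v_0t$ and $\overline{v_0t}=\bar v_{-1}t^{-1}$ are unitary. The formula follows on moving every $t$ to the right. If $h\neq0$ there are no non-zero fixed vectors. If $h=0$ the fixed vectors are spanned by the pairings in $\EE$, by Lemma~\ref{lem:admissible} or by Schur--Weyl duality in each factor of $U_N^r$. So $v_0t$ generates $G_\EE$.
\end{proof}

\begin{remark}
We claim no novelty for these two lemmas. Crossed product models of this kind appear in \cite{BDV13,BB17a}, and partitions with restricted crossings in \cite{SW19}. As we recall it, Mang's thesis \cite{Mang} also describes these quantum groups by graph products.
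\end{remark}

\subsection{Regions and paths}

For the rest of this section we fix $D$ and write $K=K_D$. Put $\ell\prec\ell'$ if $\ell'-\ell\in D\setminus\{0\}$. This is a strict partial order because $D$ is a semigroup. Two distinct walls may cross exactly when they are incomparable.

\begin{definition}
A \emph{region} is a subset of $\Z$ that is downward closed for $\prec$ and differs from the set of negative integers by a finite set. The regions $x_h:=\{\ell:\ell<h\}$ are called \emph{standard}. A \emph{path} from $x$ to $y$ is a wall word that leads from $x$ to $y$ through regions, where $(\ell,+)$ adds an absent wall $\ell$ and $(\ell,-)$ removes a present one. It is a \emph{loop} if $x=y$, and it is \emph{straight} if it visits only standard regions.
\end{definition}

A region records the walls that one is inside. When $D=\N_0$ no walls cross and every region is standard, as for the tubes of \cite{BR25}.

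Regions are closed under finite unions and intersections. If $x\subseteq y$, then adding the walls of $y\setminus x$ in numerical order is a path. So any two regions are joined by a path that passes through their intersection and uses only the walls in which they differ. We say that $\ell$ \emph{borders} $x$ if adding or removing $\ell$ gives a region. This means that $x$ contains every $\ell'\prec\ell$ and no $\ell'\succ\ell$.

\begin{lemma}\label{lem:straight}
Let $\gamma$ be a path between standard regions. There is a straight path $\lambda$ with the same endpoints and a $K$-intertwiner $J:v^\gamma\to v^\lambda$ given by inserting cups and permuting legs. In particular $J$ is a non-zero multiple of an isometry.
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_m$ be the regions visited, and choose $g<g'$ with $x_g\subseteq y_i\subseteq x_{g'}$ for all $i$. By inserting nested cups we can add any detour $\tau\bar\tau$ to a path. At each $y_i$ add a detour that descends to $x_g$ and returns in numerical order. The first descent and the last ascent are straight. Between them lie $m$ hills, the $i$th of which ascends from $x_g$ to $y_{i-1}\cup y_i$ and descends again.

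At the top of each hill add a detour up to $x_{g'}$ and back. Every hill now ascends from $x_g$ to $x_{g'}$ and then descends. An ascending path lists its walls in an order compatible with $\prec$, so two walls that are out of numerical order are incomparable. We can therefore sort each ascent, and likewise each descent, by flips that are $K$-intertwiners. The resulting path is straight.
\end{proof}

\subsection{Tubes}

Let $\RR(x,y)$ be the class of representations of $K$ that are equivalent to a subrepresentation of $v^\gamma$ for some path $\gamma$ from $x$ to $y$. For $\sigma\in\RR(y,x)$ and $\alpha\in\RR(x,x)$ define
\[
\Psi_\sigma:\HH_\alpha\to\HH_{\sigma\alpha\bar\sigma},\qquad \Psi_\sigma(\xi)=\sum_ie_i\otimes\xi\otimes\bar e_i,
\]
where $(e_i)$ is an orthonormal basis of $\HH_\sigma$. This map encloses $\xi$ in a tube with wall $\sigma$, and is our version of the endofunctor in \cite{BR25}. It commutes with $U_N$, but in general it is not a $K$-intertwiner. Contracting both copies of $\bar\sigma\sigma$ in $\Psi_{\bar\sigma}\Psi_\sigma(\xi)$ gives $(\dim\sigma)\xi$. Hence $\xi$ is $K$-fixed if and only if $\Psi_\sigma(\xi)$ is.

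In this subsection $G$ is a quantum group with $U_N\subseteq G\subseteq U_N^+$ and $\EE(G)=\II_D$. For a straight loop $\lambda$ with sign word $\epsilon$ we write $\Fix_G(\lambda):=\Fix_G(\epsilon)$. The walls of a straight loop at $x_h$ are its levels shifted by $h$. So Lemma~\ref{lem:admissible} shows that
\begin{equation}\label{eq:straight}
\begin{gathered}
\text{every $K$-intertwiner between straight loops at the same region}\\
\text{is a $G$-intertwiner.}
\end{gathered}
\end{equation}

\begin{definition}\label{def:F}
For $\alpha\in\RR(x,x)$, let $F_x(\alpha)$ be the space of all $\xi\in\HH_\alpha$ such that
\[
T\Psi_\sigma(\xi)\in\Fix_G(\lambda)
\]
for every $h\in\Z$, every $\sigma\in\RR(x_h,x)$, every straight loop $\lambda$ at $x_h$, and every $K$-intertwiner $T:\sigma\alpha\bar\sigma\to v^\lambda$. We omit $x$ when it is clear.
\end{definition}

\begin{prop}\label{prop:F}
The spaces $F_x(\alpha)$ have the following properties.
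\begin{enumerate}
\item They contain the $K$-fixed vectors, and are preserved by $K$-intertwiners between members of $\RR(x,x)$.
\item They are closed under the maps $\Psi_\sigma$, under rotation and reflection, and under tensor products at a common region.
\item If $\lambda$ is a straight loop, then $F(v^\lambda)=\Fix_G(\lambda)$.
\item Every vector in $F_x(\alpha)$ is fixed by $U_N$.
\item If $p$ is a pairing of a loop $\gamma$ and $\xi_p\in F(v^\gamma)$, then $\xi_p$ is $K$-fixed.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (1) follows from \eqref{eq:straight} and the identity $\Psi_\sigma S=(1\otimes S\otimes1)\Psi_\sigma$.

For (2), closure under tubes follows from $\Psi_{\sigma'}\Psi_\sigma=\Psi_{\sigma'\sigma}$. If $\alpha\in\RR(x,y)$, $\beta\in\RR(y,x)$ and $\xi\in F_x(\alpha\beta)$, then the rotation of $\xi$ is obtained by contracting $\bar\alpha\alpha$ in $\Psi_{\bar\alpha}(\xi)$, so it lies in $F_y(\beta\alpha)$. Reflection commutes with $\Psi_\sigma$ and preserves both $K$-intertwiners and $G$-fixed vectors.

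Now let $\xi\in F_x(\alpha)$ and $\eta\in F_x(\beta)$, and let $\sigma\in\RR(x_h,x)$. Lemma~\ref{lem:straight} gives isometric intertwiners $J$ and $J'$ from $\sigma\alpha\bar\sigma$ and $\sigma\beta\bar\sigma$ into straight loops at $x_h$. The vector $\zeta=J\Psi_\sigma(\xi)\otimes J'\Psi_\sigma(\eta)$ is $G$-fixed. Applying $J^*\otimes J'^*$ to it and contracting the middle $\bar\sigma\sigma$ gives $\Psi_\sigma(\xi\otimes\eta)$. So each vector $T\Psi_\sigma(\xi\otimes\eta)$ in Definition~\ref{def:F} is the image of $\zeta$ under a $K$-intertwiner between straight loops, and is $G$-fixed by \eqref{eq:straight}.

For (3), taking $\sigma$ trivial shows that $F(v^\lambda)\subseteq\Fix_G(\lambda)$. Conversely, let $\xi\in\Fix_G(\lambda)$, and let $\sigma$ and $T$ be as in Definition~\ref{def:F}. Both ends of $\sigma$ are standard, so there is an isometric intertwiner $J:\sigma\to v^\omega$ with $\omega$ straight. The vector $\Psi_{v^\omega}(\xi)$ is $G$-fixed, and $J^*\otimes1\otimes\bar J^*$ maps it to $\Psi_\sigma(\xi)$. Hence $T\Psi_\sigma(\xi)$ is $G$-fixed by \eqref{eq:straight}.

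For (4) and (5), let $\sigma=v^\tau$ for a path $\tau$ from $x_0$ to $x$. By (1) we may assume that $\alpha=v^\gamma$. Let $J$ be the map that Lemma~\ref{lem:straight} gives for $\tau\gamma\bar\tau$. Then $J\Psi_\sigma$ is injective, commutes with $U_N$, and sends $F_x(\alpha)$ to vectors fixed by $G\supseteq U_N$. This proves (4). In (5) we have $J\Psi_\sigma(\xi_p)=\xi_q$ for a pairing $q$ of a straight loop. Since $q\in\EE(G)=\II_D$, the vector $\xi_q$ is $K$-fixed. Hence so are $\Psi_\sigma(\xi_p)$ and $\xi_p$.
\end{proof}

\subsection{Letters}

\begin{definition}
A \emph{letter} from $x$ to $y$ on the wall $\ell$ is a non-trivial irreducible representation of $K$ that occurs in $v^\gamma$ for a path $\gamma$ from $x$ to $y$ using only the wall $\ell$. A \emph{letter path} $a_1\cdots a_n$ is a sequence of letters, each starting where the previous one ends. It is \emph{reduced} if between any two letters on the same wall $\ell$ there is a letter on a wall $\ell'$ with $\ell'\prec\ell$ or $\ell\prec\ell'$.
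\end{definition}

If $\ell$ borders $x$, then the loop at $x$ that crosses $\ell$ and returns is the direct sum of the trivial representation and one letter. We call this letter \emph{adjoint}. It is self-conjugate, and $SU_N$ acts on it by the adjoint representation.

\begin{lemma}\label{lem:letters}
\begin{enumerate}
\item If $a$ is a letter, then $\cas(a)>0$, $\dim a>1$, and $\bar aa$ contains the adjoint letter.
\item A letter path that is not reduced is equivalent to a direct sum of shorter letter paths, possibly empty, with the same endpoints.
\item A reduced letter path is an irreducible representation of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path on one wall has alternating signs. So a scalar $z\in U_N$ acts on it as $z^q$ with $q\in\{0,1,-1\}$, and $q=0$ exactly for loops.

If $H=U_N^+$, then a letter is some $f_m$ with $m\geq1$, and (1) follows from Lemma~\ref{lem:convex} and the fusion rules. Suppose that $H=U_N$. Since $N\geq2$, a letter cannot be a power of the determinant. So the Lie algebra of $SU_N$ acts faithfully on it, which gives (1).

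Whether $\ell$ borders a region does not depend on the walls incomparable with $\ell$. So exchanging neighbouring letters on incomparable walls gives an equivalent letter path with the same endpoints. If a letter path is not reduced, such exchanges bring two letters on one wall together. Their product is a sum of letters and trivial representations, and the latter occur only for loops. This proves (2).

Statement (3) is the theorem of Caspers and Fima \cite[Theorem~4.4]{CF17} that, in a graph product of compact quantum groups, a reduced word in non-trivial irreducible representations of the factors is irreducible.
\end{proof}

\section{The classification}\label{sec:main}

In the model of Lemma~\ref{lem:model} for $G_{\SSS_r}$, each $v_\ell$ occurs $N$ times in the $rN$th tensor power of $u$. That power therefore contains the one-dimensional representation
\[
\delta_r:=\det(v_0)\cdots\det(v_{r-1})\,t^{rN}.
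\]
With this notation our main result is as follows.

\begin{thm}\label{thm:main}
Let $N\geq2$.
\begin{enumerate}
\item Every compact quantum group $G$ with $U_N\subseteq G\subseteq U_N^+$ is easy. Thus $G=G_{\SSS_r}$ for some $r\geq1$, or $G=G_{\II_D}$ for some subsemigroup $D$ of $\N_0$.
\item These quantum subgroups of $U_N^+$ are pairwise distinct, except that when $N=2$ the semigroups $D\cup\{0\}$ and $D\setminus\{0\}$ give the same one.
\item The compact quantum groups between $SU_N$ and $U_N^+$ that do not contain $U_N$ are exactly those obtained from $G_{\SSS_r}$ by imposing the relation $\delta_r^s=1$, where $r,s\geq1$. Different pairs $(r,s)$ give different quantum subgroups.
\end{enumerate}
\end{thm}

To prove (1) we show that $G=G_{\EE(G)}$. We start with the words that involve a single wall. Let $p_3$ be the pairing $\{1,4\},\{2,5\},\{3,6\}$ of $(+,-,+,-,+,-)$.

\begin{prop}\label{prop:onewall}
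Suppose that $U_N\subseteq G\subseteq U_N^+$ and $p_3\notin\EE(G)$. Then $\Fix_G(\epsilon)=\Fix_{U_N^+}(\epsilon)$ for every alternating sign word $\epsilon$.
\end{prop}

\begin{proof}
Suppose not. Choose a shortest alternating word with a $G$-fixed unit vector $\xi$ orthogonal to all non-crossing pairings. As $\xi$ is fixed by $U_N$, it is a linear combination of pairings, and the length is an even number $2k$. For $k\leq2$ all pairings are non-crossing. For $k=3$ the only crossing one is $p_3$, up to rotation. Hence $k\geq4$.

Contracting two cyclically neighbouring legs of $\xi$ gives a shorter $G$-fixed vector orthogonal to the non-crossing pairings, which must be zero. So the density of $\xi$ on $m$ consecutive legs is an intertwiner supported on $f_m$. For $m<k$ the minimality of $k$ shows that $f_m$ is irreducible for $G$. The density is then a scalar on $f_m$, so $\|z_A\|^2=c_m$ whenever $A$ consists of $m<k$ consecutive legs.

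Number the legs modulo $2k$ so that leg $0$ has sign $+$, and put
\[
A=\{1,\dots,k-2\},\qquad A'=\{-1,\dots,-(k-2)\},\qquad B=\{k-1,k,k+1\}.
\]
Expanding $\|z_0+z_A\|^2=c_{k-1}$ gives $2\langle z_0,z_A\rangle=\Delta_{k-1}-1$, and the same holds for $A'$. Since $z_0+z_A+z_{A'}+z_B=0$, we obtain
\begin{equation}\label{eq:opposite}
\langle z_0,z_B\rangle=-\Delta_{k-1}\leq-\Delta_3.
\end{equation}
We show that one leg cannot be this strongly correlated with $B$.

Suppose that $k$ is even, so that $B$ has signs $(-,+,-)$. On the legs $\{0\}\cup B$ the vector $\xi$ is supported on $V\otimes f_3$. Both pairings of these four legs join two neighbouring legs of $B$, so $V\otimes f_3$ has no non-zero $U_N$-fixed vector. Its highest weights therefore satisfy $|\mu|=0$ and $\mu\neq0$. For such a weight
\[
\sum_i\mu_i^2\geq2\qquad\text{and}\qquad\sum_{i<j}(\mu_i-\mu_j)\geq(N-1)(\mu_1-\mu_N)\geq2(N-1).
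\]
By \eqref{eq:cas} we have $C\geq2N^2/(N^2-1)=c_2$ on $V\otimes f_3$. Hence
\[
c_2\leq\|z_0+z_B\|^2=1+c_3+2\langle z_0,z_B\rangle.
\]
So $\langle z_0,z_B\rangle\geq-(1+\Delta_3)/2>-\Delta_3$, contradicting \eqref{eq:opposite}.

Suppose that $k$ is odd, so that $B$ has signs $(+,-,+)$. Every highest weight $\mu$ on the legs $B$ satisfies $|\mu|=1$ and $\mu_N\geq-1$. Tensoring with $V$ raises one entry $\mu_i$ by $1$. By \eqref{eq:cas}, the operator $\sum_sZ_s^{\{0\}}Z_s^B$ acts on the corresponding component as
\[
\frac{N}{N^2-1}\Big(\mu_i+1-i-\frac1N\Big)\geq-\frac{N^2+1}{N^2-1}=-\Delta_2.
\]
So $\langle z_0,z_B\rangle\geq-\Delta_2>-\Delta_3$, which again contradicts \eqref{eq:opposite}.
\end{proof}

\begin{prop}\label{prop:semigroup}
If $U_N\subseteq G\subseteq U_N^+$ and $\EE(G)=\II_D$, then $G=G_{\II_D}$.
\end{prop}

The proof uses two lemmas, for which we keep the notation of Section~\ref{sec:tubes}. A \emph{relation of length $n$} is a closed letter path $a_1\cdots a_n$ together with a unit vector $\xi\in F(a_1\cdots a_n)$ that is not $K$-fixed. We call it \emph{shortest} if there is no relation of smaller length. Rotations of a shortest relation are shortest relations. The letter path of a shortest relation is reduced, by Lemma~\ref{lem:letters}(2) and Proposition~\ref{prop:F}(1). By Proposition~\ref{prop:F}(4) we may use Notation~\ref{note:z}, where each letter now counts as one leg.

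\begin{lemma}\label{lem:antipodal}
Let $\xi\in F(a_1\cdots a_n)$ be a shortest relation. Then $n=2k$ is even, the density of $\xi$ on any $k$ cyclically consecutive letters is a scalar, and $z_i+z_{i+k}=0$ for every $i$.
\end{lemma}

\begin{proof}
We first exclude $n=1$. Suppose that $a_1$ is a loop at $x$ on the wall $\ell$. Let $x'=x_\ell$ if $\ell\notin x$, and $x'=x_{\ell+1}$ otherwise. Since $\ell$ borders both $x$ and $x'$, they differ only in walls incomparable with $\ell$. Let $\sigma$ be the representation of a path from $x'$ to $x$ using only these walls. The flip $\sigma a_1\to a_1\sigma$ is a $K$-intertwiner. Applying it to $\Psi_\sigma(\xi)$ and contracting $\sigma\bar\sigma$ shows that $\xi\in F_{x'}(a_1)$.

Loops at $x'$ on the wall $\ell$ are straight. So $\xi$ is a $G$-fixed vector of an alternating word, by Proposition~\ref{prop:F}(3). It is therefore fixed by $H$: this is clear if $H=U_N$, and follows from Proposition~\ref{prop:onewall} if $H=U_N^+$, because then $0\in D$ and $p_3\notin\II_D$. Thus $\xi$ is $K$-fixed, a contradiction. Hence $n\geq2$.

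Let $j\geq1$ satisfy $2j-2<n$, and put $\alpha=a_1\cdots a_j$. By Proposition~\ref{prop:F} the density $\rho$ of $\xi$ on $\alpha$ lies in $F(\alpha\bar\alpha)$. If $j=1$, then $\alpha\bar\alpha$ is a sum of letter paths of length at most $1$. If $j\geq2$, it rotates to
\[
(\bar a_1a_1)\,a_2\cdots a_{j-1}\,(a_j\bar a_j)\,\bar a_{j-1}\cdots\bar a_2,
\]
which is a sum of letter paths of length at most $2j-2$. In both cases these lengths are less than $n$, so $\rho$ is a $K$-intertwiner. Since $\alpha$ is reduced, $\rho$ is a scalar by Lemma~\ref{lem:letters}(3). The same holds after any rotation of $\xi$.

It follows that $\|z_i\|^2=\cas(a_i)>0$. As the $Z_s$ act tracelessly, it also follows that $z_i\perp z_{i'}$ whenever $i\neq i'$ have cyclic distance less than $n/2$. The $z_i$ sum to zero, so they cannot all be orthogonal, and $n=2k$ is even. Finally, the $k$ vectors $z_i+z_{i+k}$ are mutually orthogonal and sum to zero, so each of them vanishes.
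\end{proof}

\begin{lemma}\label{lem:doubling}
Let $\xi\in F(a_1\cdots a_{2k})$ be a shortest relation, and put $w=a_2\cdots a_k$. Then there is a shortest relation on $b\,w\,b'\,\bar w$, where $b$ and $b'$ are adjoint letters on the walls of $a_1$ and $a_{k+1}$. Up to normalisation, it is a component of the density of $\xi$ on $a_1wa_{k+1}$.
\end{lemma}

\begin{proof}
Write $\xi=\sum_{i,j}e_i\otimes\xi_{ij}\otimes e'_j$, where $(e_i)$ and $(e'_j)$ are orthonormal bases for $a_1$ and $a_{k+2}\cdots a_{2k}$. The density on the $k$ letters $a_{k+2},\dots,a_{2k},a_1$ is a scalar. So the vectors $\xi_{ij}$ are orthogonal and non-zero, and the vectors $R_{ii'}=\sum_j\xi_{ij}\otimes\bar\xi_{i'j}$ are linearly independent. The density of $\xi$ on $a_1wa_{k+1}$ rotates to
\[
\eta=\sum_{i,i'}(\bar e_{i'}\otimes e_i)\otimes R_{ii'}\in F\big((\bar a_1a_1)\,w\,(a_{k+1}\bar a_{k+1})\,\bar w\big).
\]
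By Lemma~\ref{lem:letters}(1), $\bar a_1a_1$ contains an adjoint letter $b$. By linear independence, projecting the first factor of $\eta$ onto $b$ leaves a non-zero vector. So $\eta$ has a non-zero component $\eta'\in F(b\,w\,b'\,\bar w)$ for some irreducible $b'\subseteq a_{k+1}\bar a_{k+1}$.

The representation $a_1wa_{k+1}$ is irreducible. So the only $K$-fixed vectors of $\bar a_1a_1wa_{k+1}\bar a_{k+1}\bar w$ are the multiples of its rotated identity operator, and these have no component along $b$. Hence $\eta'$ is not $K$-fixed. By minimality $b'$ is non-trivial, and $\eta'$ is a multiple of a shortest relation.

By Lemma~\ref{lem:antipodal}, $\eta'$ is fixed by $SU_N$ acting on the two letters $b$ and $b'$ alone, and its density on $b'$ is a scalar. Therefore every $SU_N$-constituent of $b'$ is the adjoint representation. If $H=U_N$, this shows that $b'$ is adjoint, since the centre acts trivially on loops. If $H=U_N^+$, then $b'=f_m$ with $c_m=c_2$, and $m=2$ by Lemma~\ref{lem:convex}.
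\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:semigroup}]
It suffices to show that there are no relations. Indeed, a straight loop is a closed letter path, so Proposition~\ref{prop:F}(3) and Lemma~\ref{lem:admissible} then show that $\Fix_G(\epsilon)$ is spanned by pairings in $\II_D$ for every balanced $\epsilon$. For other words $\Fix_G(\epsilon)=0$, because $G$ contains $U_N$.

So suppose that there is a shortest relation, of length $2k$. Applying Lemma~\ref{lem:doubling} and rotating by one letter replaces the first $k$ letters $a_1,\dots,a_k$ by $a_2,\dots,a_k,b'$. After $k$ such steps the first $k$ letters are adjoint. One more application gives a shortest relation $\xi\in F(b_1\cdots b_{2k})$ in which all the letters are adjoint, and hence are loops at a single region.

Let $\gamma_i$ be the two-step loop containing $b_i$, and let $\theta_i$ be its cup. Let $\pi_{ij}$ be the vector of the pairing that joins the $+$ of each of $\gamma_i,\gamma_j$ to the $-$ of the other. The $SU_N$-fixed vectors of $\HH_{b_i}\otimes\HH_{b_j}$ are the multiples of
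\[
\kappa_{ij}=\pi_{ij}-\tfrac1N\,\theta_i\otimes\theta_j.
\]
By Lemma~\ref{lem:antipodal}, $\xi$ is therefore a multiple of $\bigotimes_{i=1}^k\kappa_{i,i+k}$, where the subscripts indicate the legs.

Suppose that $k\geq3$, and put $w=b_2\cdots b_k$. The density of $\xi$ on $b_1wb_{k+1}$ is an operator on $b_1$ and $b_{k+1}$ tensored with a scalar on $w$. So the relation on $b\,w\,b'\,\bar w$ given by Lemma~\ref{lem:doubling} is a vector on $b$ and $b'$ tensored with the cup on $w$ and $\bar w$. Its density on the letters in positions $2$ and $2k$ has rank one. But the positions $2k,1,2$ are cyclically consecutive, so this density is a scalar by Lemma~\ref{lem:antipodal}. This is a contradiction.

Suppose that $k=1$. Then $\pi_{12}$ differs from a non-zero multiple of $\xi$ by a $K$-fixed vector. So $\pi_{12}$ lies in $F(v^{\gamma_1\gamma_2})$ and is not $K$-fixed. This contradicts Proposition~\ref{prop:F}(5).

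Finally suppose that $k=2$, and that the walls are $(\ell_1,\ell_2,\ell_3,\ell_4)$. Lemma~\ref{lem:doubling} gives a shortest relation of adjoint letters on the walls $(\ell_1,\ell_2,\ell_3,\ell_2)$. Rotating and applying the lemma again gives one on $(\ell_2,\ell_3,\ell_2,\ell_3)$. So we may assume that $\gamma_1=\gamma_3$ and $\gamma_2=\gamma_4$. Then
\[
\pi_{13}\otimes\theta_2\otimes\theta_4,\qquad \theta_1\otimes\theta_3\otimes\pi_{24},\qquad \theta_1\otimes\theta_2\otimes\theta_3\otimes\theta_4
\]
are admissible non-crossing pairings. Hence the pairing $\pi_{13}\otimes\pi_{24}$ differs from $\kappa_{13}\otimes\kappa_{24}$ by a $K$-fixed vector. This again contradicts Proposition~\ref{prop:F}(5).
\end{proof}

The other family reduces to a question about classical groups, as in \cite{BBCC13}.

\begin{prop}\label{prop:cyclic}
If $U_N\subseteq G\subseteq U_N^+$ and $\EE(G)=\SSS_r$, then $G=G_{\SSS_r}$.
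\end{prop}

\begin{proof}
We use Lemma~\ref{lem:model}. The centre of $U_N^r$ acts trivially on every straight loop, and $v_0\cdots v_{r-1}\bar v_{r-1}\cdots\bar v_0$ is a faithful self-conjugate representation of $PU_N^r$. So the degree zero part of $\OO(G_{\SSS_r})$ is $\OO(PU_N^r)$. Its image in $\OO(G)$ is $\OO(L)$ for a closed subgroup $L\subseteq PU_N^r$ that contains the diagonal. On balanced words, $G$ and $L$ have the same fixed vectors. It suffices to show that $L=PU_N^r$.

Let $0\leq i,j<r$ be distinct. Since $PU_N$ is simple, the image of $L$ in the coordinates $i,j$ is either the diagonal or $PU_N^2$. Suppose that it is the diagonal. In the word of $r$ signs $+$ followed by $r$ signs $-$, take the non-crossing pairing and exchange the right-hand ends of the strings of levels $i$ and $j$. The resulting pairing is fixed by $L$ and is not in $\SSS_r$, a contradiction.

So for every $j\neq i$ the subgroup $\{g\in L:g_j=1\}$ maps onto the $i$th factor. As $PU_N$ is perfect, taking iterated commutators of these subgroups shows that $L$ contains the $i$th factor. Hence $L=PU_N^r$.
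\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Statement (1) follows from Theorem~\ref{thm:MW}, applied to $\EE(G)$, and Propositions~\ref{prop:semigroup} and~\ref{prop:cyclic}.

For (2), let $\EE$ be $\SSS_r$ or $\II_D$, and assume that $0\notin D$ if $N=2$. We show that $\EE(G_\EE)=\EE$. Let $K$ be as in Lemma~\ref{lem:model}. Suppose that $g_{\ell,1},\dots,g_{\ell,N}$ are elements of a discrete group such that the matrices $\diag(g_{\ell,1},\dots,g_{\ell,N})$ satisfy the defining relations of the $v_\ell$. If $\xi_p$ is fixed by $G_\EE$, then for every labelling $i_1,\dots,i_m$ of the points that is constant along strings we have
\begin{equation}\label{eq:word}
g_{\ell_1,i_1}^{\epsilon_1}\cdots g_{\ell_m,i_m}^{\epsilon_m}=1,
\end{equation}
where $\ell_1,\dots,\ell_m$ are the levels. Let $p\notin\EE$. We choose elements and labels that violate \eqref{eq:word}, taking all unspecified elements to be $1$.

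Suppose that some string joins different levels $\ell$ and $\ell'$, where levels are read modulo $r$ if $\EE=\SSS_r$. Label this string $1$ and the others $2$, and let $g_{\ell,1}$ generate $\Z$. Then \eqref{eq:word} fails. Otherwise $\EE=\II_D$ and two strings of levels $\ell,\ell'$ cross with $|\ell-\ell'|\in D$. If $\ell\neq\ell'$, label both $1$ and the others $2$, and let $g_{\ell,1},g_{\ell',1}$ be free generators. If $\ell=\ell'$, then $N\geq3$. Label the two strings $1$ and $2$ and the others $3$, and let $g_{\ell,1},g_{\ell,2}$ be free generators. In either case the word in \eqref{eq:word} is a non-trivial commutator. So $\EE(G_\EE)=\EE$, and these quantum groups are distinct by Theorem~\ref{thm:MW}.

When $N=2$, each $f_m$ stays irreducible on $U_2$, by the Clebsch--Gordan rule. A straight loop decomposes under $K_{D\cup\{0\}}$ into reduced letter paths. By Lemma~\ref{lem:letters}, the non-empty ones remain irreducible of dimension greater than $1$ under $K_{D\setminus\{0\}}$. So the two semigroups give the same fixed vectors. This proves (2).

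For (3), let $SU_N\subseteq G\subseteq U_N^+$. Let $\widetilde G$ be the quantum group generated by $u\otimes z$ in $\OO(G)\otimes\C[z,z^{-1}]$, where $z$ is a group-like unitary. It has the same fixed vectors as $G$ on balanced words, and only zero on the others. Hence $\widetilde G$ contains both $G$ and $U_N$, and it is easy by (1). The endomorphisms of each $u^\epsilon$ are the same for $G$ and $\widetilde G$, so irreducible representations of $\widetilde G$ stay irreducible on $G$. Consequently $G$ is determined by $\widetilde G$ and the group $Q$ of one-dimensional representations of $\widetilde G$ that become trivial on $G$. If $Q$ is trivial, then $G=\widetilde G$.

If $\widetilde G=G_{\II_D}$, then its irreducible representations have the form $\alpha t^h$, with $\alpha$ a reduced letter path from $x_0$ to $x_h$. Only the trivial one has dimension $1$, so $Q$ is trivial.

If $\widetilde G=G_{\SSS_r}$, then a one-dimensional subrepresentation of $u^\epsilon$ has the form $\prod_{\ell=0}^{r-1}\det(v_\ell)^{m_\ell}t^h$. Here $Nm_\ell$ is the sum of the signs at levels congruent to $\ell$. These $r$ sums differ by at most $1$ and add up to $h$. So the $m_\ell$ are all equal, and the representation is a power of $\delta_r$. Hence, if $G$ does not contain $U_N$, then $Q$ is generated by $\delta_r^s$ for some $s\geq1$.

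Conversely, fix $r,s\geq1$. The element $\delta_r$ is a central group-like unitary of degree $rN$, so $\delta_r^s-1$ generates a Hopf $*$-ideal of $\OO(G_{\SSS_r})$. Comparing highest and lowest degrees shows that this ideal contains no non-zero homogeneous element. So the quantum subgroup $G$ that it defines has $\widetilde G=G_{\SSS_r}$. Moreover $G$ contains the group $\{g\in U_N:\det(g)^{rs}=1\}\supseteq SU_N$, on which $\delta_r=\det^r$ has order exactly $s$. Hence $Q$ is generated by $\delta_r^s$. So each pair $(r,s)$ occurs for exactly one $G$, and this $G$ does not contain $U_N$.
\end{proof}

The classification reduces the question of whether a quantum group containing $SU_N$ is all of $U_N^+$ to two identities.

\begin{cor}
Suppose that $SU_N\subseteq G\subsetneq U_N^+$. Then at least one of the identities
\[
ab^*c=cb^*a,\qquad ab^*c^*d=c^*dab^*
\]
holds for all entries $a,b,c,d$ of $u$.
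\end{cor}

\begin{proof}
A proper subsemigroup $D$ of $\N_0$ omits $0$ or $1$. In the model of Lemma~\ref{lem:model}, the first identity holds when $0\notin D$ and the second holds when $1\notin D$. Both hold in every $G_{\SSS_r}$. The result now follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{example}
Let $N\geq3$, and let $\Gamma$ be any non-abelian group with two generators $g$ and $h$. The matrix $\diag(g,h,1,\dots,1)$ makes the dual of $\Gamma$ a quantum subgroup of $U_N^+$ in which both identities fail. So no proper quantum subgroup of $U_N^+$ contains both $SU_N$ and this dual. In particular $U_N^+$ is topologically generated by $SU_N$ and the dual of $S_3$.
\end{example}

\end{document}
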